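# The reduced C\*-algebra of SL₃(ℤ) fails Grothendieck's approximation property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the reduced C\*-algebra of $\mathrm{SL}_3(\mathbb Z)$ fails the Banach space approximation property. So do its full C\*-algebra, its Fourier algebra, and its noncommutative $L_q$-spaces for $q>4$ and $q<4/3$. The same holds for $\mathrm{Sp}_4(\mathbb Z)$. We also show that the reduced C\*-algebra of $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ has the approximation property but not the bounded approximation property.

## 1. Introduction

A Banach space has the *approximation property* (AP) if its identity is a limit of finite rank operators, uniformly on compact sets. It has the *bounded approximation property* (BAP) if these operators can be chosen uniformly bounded. In this paper AP and BAP always mean these Banach space properties.

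For a countable group $\Gamma$, let $L_q(\mathcal L\Gamma)$ be the noncommutative $L_q$-space of its von Neumann algebra, with trace $\tau$. The Fourier algebra $A(\Gamma)$ is identified with $L_1(\mathcal L\Gamma)$. A *group C\*-algebra* of $\Gamma$ is a completion of $\mathbb C\Gamma$ in a C\*-norm that dominates the reduced norm. The reduced algebra $C^*_r(\Gamma)$ and the full algebra $C^*(\Gamma)$ are examples.

### Previous results

Enflo [En] constructed the first Banach space without the AP. Szankowski [Sz] proved that the nonseparable space $B(\ell_2)$ fails it. In his ICM survey, de la Salle [dlS22, §2.2] points out that no natural separable example is known, and records the conjecture that $C^*_r(\mathrm{SL}_3(\mathbb Z))$ is one. The problem is listed as still open in [dlS26].

The known results for these groups concern the operator space approximation property (OAP). It is stronger than the AP, so its failure is a weaker statement.

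* Lafforgue and de la Salle [LS] proved that the OAP fails for $C^*_r(\mathrm{SL}_3(\mathbb Z))$, and for $L_q(\mathcal L\,\mathrm{SL}_3(\mathbb Z))$ when $q>4$ or $q<4/3$.
* Haagerup and de Laat [HL] proved that it fails for $C^*_r(\mathrm{Sp}_4(\mathbb Z))$. For $L_q(\mathcal L\,\mathrm{Sp}_4(\mathbb Z))$, the best range I know is $q>10$ or $q<10/9$, due to de Laat and de la Salle [dLS15].
* They also proved [dLS18] that it fails for $L_q(\mathcal L\,\mathrm{SL}_n(\mathbb Z))$ when $n\ge 2k+1$ and $|1/q-1/2|>1/(2k+2)$.
* Haagerup [Ha] proved that $C^*_r(\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z))$ fails the completely bounded version of the BAP.

Separable noncommutative $L_q$-spaces without the AP are known to exist, by Junge, Nielsen, Ruan and Xu [JNRX] for $q>80$ and by Huang and Xu [HX] for all $1<q\ne2<\infty$. Those proofs go through ultrapowers and do not identify the algebra.

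### New results

**Theorem A.** *Let $\Gamma$ be a countable group containing a copy of a finite index subgroup of $\mathrm{SL}_3(\mathbb Z)$ or of $\mathrm{Sp}_4(\mathbb Z)$. Then the following Banach spaces fail the AP:*

1. *every group C\*-algebra of $\Gamma$, in particular $C^*_r(\Gamma)$ and $C^*(\Gamma)$;*
2. *the Fourier algebra $A(\Gamma)$;*
3. *$L_q(\mathcal L\Gamma)$, for $1<q<4/3$ and for $4<q<\infty$.*

This proves the conjecture. In particular, the separable exact C\*-algebra $C^*_r(\mathrm{SL}_3(\mathbb Z))$ has no Schauder basis. For $\mathrm{Sp}_4(\mathbb Z)$, part 3 also lowers the threshold for the OAP from $10$ to $4$.

Theorem A applies to every arithmetic subgroup of an almost $\mathbb Q$-simple group of $\mathbb Q$-rank at least $2$. Indeed, such an algebraic group has a $\mathbb Q$-subgroup whose simply connected cover is $\mathrm{SL}_3$ or $\mathrm{Sp}_4$ [Ma, I.1.6.2].

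**Theorem B.** *Let $k\ge1$ and $n\ge 3k$. If $1\le q<\infty$ and $|1/q-1/2|>1/(2k+2)$, then $L_q(\mathcal L\,\mathrm{SL}_n(\mathbb Z))$ fails the AP. For $\Gamma=\bigcup_n\mathrm{SL}_n(\mathbb Z)$, the space $L_q(\mathcal L\Gamma)$ fails the AP for every $q\in[1,\infty)\setminus\{2\}$.*

**Theorem C.** *Let $\Lambda=\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$. Then $A(\Lambda)$ and all group C\*-algebras of $\Lambda$ fail the BAP. In particular, $C^*_r(\Lambda)$ has the AP but not the BAP.*

We do not treat cocompact lattices, nor the other candidate named in [dlS22], the full C\*-algebra of a free group.

### Method

We follow the strategy of de Laat and de la Salle's proof of strong property (T) [dLS15], which originates with Lafforgue [La]. One proves that two averages on an amenable subgroup are close, with a power saving. One transports this estimate by left and right translations. Estimates from different subgroups are then chained along a zig-zag path to infinity, which gives a Cauchy sequence of averages. It suffices to do this for $\mathrm{SL}_3$ and $\mathrm{Sp}_4$.

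We run this argument in a projective tensor norm, so that the limit violates Grothendieck's trace criterion, as in [En]. The compact subgroups used in [dLS15] are not available, because passing from the lattice to the Lie group requires complete boundedness. We use nilpotent subgroups instead. The ordered products of averages over root subgroups, and the idea of changing their scales and reversing their order, are due to Oppenheim [Op] for $\mathrm{SL}_3$ and to de Laat and de la Salle [dLS23] for $\mathrm{Sp}_4$. Both papers study actions on uniformly convex spaces.

The main new ingredient is Lemma 3, which gives the local estimate in the projective norm. Its use of random signs to remove off-diagonal terms follows Davie [Da] and Szankowski [Sz].

**Notation.** Put $e(\theta)=\exp(2\pi i\theta)$. For $\theta\in\mathbb R/\mathbb Z$, $|\theta|$ is the distance to $0$. We write $m\in\ell_1(\Gamma)$ as $\sum m(g)g$, multiply by convolution, and put $\check m=\sum m(g)g^{-1}$. The $\ell_q$-norm of the coefficients is $|m|_q$. For $q<\infty$, $\|m\|_q$ is the norm in $L_q(\mathcal L\Gamma)$, so $\|m\|_2=|m|_2$. Finally, $\|m\|_\infty$ is the norm in the **full** algebra $C^*(\Gamma)$.

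## 2. A trace criterion

Let $2\le p\le\infty$ and $1/p+1/p'=1$. Put $E_p=L_p(\mathcal L\Gamma)$ for $p<\infty$, and $E_\infty=C^*(\Gamma)$. For $m\in\ell_1(\Gamma)$ define
$$\Delta(m)=\sum_g m(g)\,g^{-1}\otimes g\ \in\ L_{p'}(\mathcal L\Gamma)\,\widehat\otimes\, E_p,\qquad \|m\|_{(p)}=\|\Delta(m)\|.$$
Here $\widehat\otimes$ is the projective tensor product of Banach spaces. Left translations, right translations and $m\mapsto\check m$ are isometries of both factors. Hence
$$\|m\|_{(p)}\le|m|_1,\qquad \|\alpha m\beta\|_{(p)}\le|\alpha|_1\|m\|_{(p)}|\beta|_1,\qquad \|\check m\|_{(p)}=\|m\|_{(p)}. \tag{1}$$

The pairing $\langle f,x\rangle=\tau(fx)$ is contractive on $L_{p'}\times E_p$. It is also contractive on $L_1\times\mathcal A$ for any group C\*-algebra $\mathcal A$, where $x$ is first mapped to $C^*_r(\Gamma)$. In particular $|\sum_g m(g)|\le\|m\|_{(p)}$.

Call a sequence $(\mu_n)$ in $\ell_1(\Gamma)$ a **$p$-obstruction** if

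* it is Cauchy for $\|\cdot\|_{(p)}$,
* $\mu_n(g)\to0$ for every $g$, and
* $\lim_n\sum_g\mu_n(g)\ne0$.

**Lemma 1.** *Suppose $\Gamma$ has a $p$-obstruction. If $p<\infty$, then $L_p(\mathcal L\Gamma)$ and $L_{p'}(\mathcal L\Gamma)$ fail the AP. If $p=\infty$, then $A(\Gamma)$ and all group C\*-algebras of $\Gamma$ fail the AP.*

*Proof.* We use Grothendieck's criterion [LT, Theorem 1.e.4]. Let $X$ have the AP, and let $x_i\in X$ and $f_i\in X^*$ satisfy $\sum\|f_i\|\|x_i\|<\infty$. If $\sum f_i(x)x_i=0$ for all $x\in X$, then $\sum f_i(x_i)=0$.

Let $E$ be $L_p(\mathcal L\Gamma)$ if $p<\infty$, and any group C\*-algebra if $p=\infty$. The tensors $\Delta(\mu_n)$ converge in $L_{p'}\widehat\otimes E$. Write the limit as $\sum f_i\otimes x_i$ with $\sum\|f_i\|\|x_i\|<\infty$. For $g\in\Gamma$,
$$\sum_i\langle f_i,g\rangle x_i=\lim_n\mu_n(g)g=0,\qquad \sum_i\langle g^{-1},x_i\rangle f_i=\lim_n\mu_n(g)g^{-1}=0 .$$
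By density of $\mathbb C\Gamma$, the limit induces the zero operator on both $E$ and $L_{p'}$. But $\sum_i\langle f_i,x_i\rangle=\lim_n\sum_g\mu_n(g)\neq0$. ∎

**Lemma 2.** *Having a $p$-obstruction passes to overgroups and to finite index subgroups.*

*Proof.* For $\Gamma_0\le\Gamma$, the inclusion and the conditional expectation are contractive on the $L_q$-spaces and on the full C\*-algebras. So extension by zero and restriction to $\Gamma_0$ are contractive for $\|\cdot\|_{(p)}$. This proves the first assertion.

Now let $(\mu_n)$ be a $p$-obstruction on $\Gamma$ and let $\Gamma_0$ have finite index. For each coset representative $g$, the sequence $(g^{-1}\mu_n)|_{\Gamma_0}$ is Cauchy and tends to $0$ pointwise. The limits of the total masses of these finitely many sequences have nonzero sum, so one of them is nonzero. ∎

## 3. The key lemma

Let $V\le\Gamma$ be free abelian of finite rank. Give $\widehat V=\mathrm{Hom}(V,\mathbb R/\mathbb Z)$ its Haar probability measure, and put $\hat\nu(\psi)=\sum_v\nu(v)e(\psi(v))$ for $\nu\in\ell_1(V)$. If $s$ normalises $V$, put $\psi^s(v)=\psi(svs^{-1})$. For a finite set $S$, put $u_S=|S|^{-1}\sum_{s\in S}s$.

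**Lemma 3.** *Let $S$ be a set of $N$ elements that normalise $V$ and lie in distinct cosets of $V$. Let $\nu\in\ell_1(V)$ satisfy $|\hat\nu|\le1$, and put $\Omega=\{\psi:\hat\nu(\psi)\ne0\}$. Assume that for all distinct $s,s'\in S$:*

*(a) there is no $\psi\in\widehat V$ with both $\psi^s\in\Omega$ and $\psi^{s'}\in\Omega$;*

*(b) there is $y\in V$ such that $sys^{-1}\ne s'ys'^{-1}$ and $|\psi(y)|\le N^{-2}$ for all $\psi\in\Omega$.*

*Then, for every finitely supported $U:V\to[0,1]$ and $2\le p\le\infty$,*
$$\|u_S\nu\|_{(p)}\le\Big(\frac{2\|\hat U\|_{L_1}}{\sqrt N}\Big)^{1-2/p}\big(|U|_2|\nu|_2\big)^{2/p}+\max_{s\in S}\sum_v|\nu(v)|\big(1-U(svs^{-1})\big).$$

*Proof.* The elements $vs$, for $v\in V$ and $s\in S$, are distinct. Put
$$m=\frac1N\sum_{s,v}U(v)\,\nu(s^{-1}vs)\,vs .$$
Without the factor $U(v)$ this would be $u_S\nu$. So $|u_S\nu-m|_1$ is at most the last term in the statement, and by (1) it remains to bound $\|m\|_{(p)}$.

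Choose independently a uniform $\chi\in\widehat V$ and uniform signs $\varepsilon_s=\pm1$. Define
$$F=\sum_{s,v}\varepsilon_s\,e(\chi(v))\,U(v)\,vs,\qquad G=\frac1N\sum_{s,v}\varepsilon_s\,e(\chi(v))\,\nu(s^{-1}vs)\,vs .$$
The random variables $\varepsilon_se(\chi(v))$ are orthonormal. Hence $\Delta(m)=\mathbb E[F^*\otimes G]$, and
$$\|m\|_{(p)}\le\mathbb E\big[\|F\|_{p'}\|G\|_p\big]. \tag{2}$$
Clearly
$$\|F\|_2=N^{1/2}|U|_2,\qquad\|G\|_2=N^{-1/2}|\nu|_2. \tag{3}$$

*The $L_1$-norm of $F$.* We have $F=f\sum_s\varepsilon_ss$, where $f=\sum_ve(\chi(v))U(v)v$. In $\mathcal LV\cong L_\infty(\widehat V)$, the element $f$ is a translate of $\hat U$. Factor it there as $f=f_1f_2$ with $\|f_1\|_2^2=\|f_2\|_2^2=\|\hat U\|_{L_1}$. The elements $f_2s$ are supported on distinct cosets, so they are orthogonal in $L_2$. Therefore
$$\|F\|_1\le\|f_1\|_2\,\Big\|\sum_s\varepsilon_sf_2s\Big\|_2=N^{1/2}\|\hat U\|_{L_1}. \tag{4}$$

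*The C\*-norm of $G$.* Write $G=N^{-1}\sum_s\varepsilon_sG_ss$ with $G_s\in\ell_1(V)$. Then $\hat G_s(\psi)=\hat\nu((\psi+\chi)^s)$. By (a), $G_s^*G_{s'}=0$ for $s\neq s'$. Hence
$$G^*G=N^{-2}\sum_s s^{-1}G_s^*G_ss\ \in\ \ell_1(V).$$
The Fourier transform of $s^{-1}G_ss$ is $\psi\mapsto\hat\nu(\psi+\chi^s)$. It follows that
$$\|G\|_\infty^2\le N^{-2}\max_\psi\#\{s\in S:\psi+\chi^s\in\Omega\}.$$

For each pair $\{s,s'\}$ fix $y$ as in (b), and call the pair *bad* if $|\chi^s(y)-\chi^{s'}(y)|\le2N^{-2}$. If $\psi+\chi^s$ and $\psi+\chi^{s'}$ both lie in $\Omega$, then the pair is bad. So the maximum above is at most $1$ plus the number of bad pairs.

The difference $\chi^s(y)-\chi^{s'}(y)$ is the value of $\chi$ at a nontrivial element of the torsion-free group $V$. It is therefore uniform on $\mathbb R/\mathbb Z$, and each pair is bad with probability at most $4N^{-2}$. There are at most $N^2/2$ pairs, so
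$$\mathbb E\|G\|_\infty^2\le3N^{-2}. \tag{5}$$

By Hölder's inequality,
$$\|F\|_{p'}\le\|F\|_1^{1-2/p}\|F\|_2^{2/p},\qquad \|G\|_p\le\|G\|_\infty^{1-2/p}\|G\|_2^{2/p}.$$
Insert these in (2) and use (3), (4), (5) and Jensen's inequality. ∎

## 4. Local estimates on nilpotent subgroups

### Averages on cyclic subgroups

Fix a smooth even function $\varphi:\mathbb R\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. For an integer $t\ge1$ put $\kappa_t(n)=2^{-t}\hat\varphi(2^{-t}n)$, $n\in\mathbb Z$. This kernel is real and even. It need not be positive. Poisson summation gives
$$\sum_n\kappa_t(n)e(n\theta)=\varphi(2^t|\theta|)\qquad(\theta\in\mathbb R/\mathbb Z).$$
We read off three facts:

* $\sum_n\kappa_t(n)=1$;
* $\kappa_{t'}*\kappa_t=\kappa_t$ whenever $t'<t$;
* the Fourier transform of $\kappa_t-\kappa_{t+1}$ has modulus at most $1$, and vanishes unless $2^{-t-2}\le|\theta|\le2^{-t}$.

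Since $\hat\varphi$ is a Schwartz function, we also have, for $j=0,1,2$ and $r\in\mathbb Z$,
$$\sum_n|n|^j|\kappa_t(n)|\lesssim2^{jt},\qquad|\kappa_t|_\infty+|\kappa_t|_2^2\lesssim2^{-t},\qquad|\kappa_t(\cdot+r)-\kappa_t|_1\lesssim|r|2^{-t}. \tag{6}$$

We will use cutoffs $n\mapsto\varphi(n/L)$. By Poisson summation, their Fourier transforms have $L_1$-norm at most $\|\hat\varphi\|_{L_1(\mathbb R)}$, for every $L>0$.

For $g\in\Gamma$ put $g[t]=\sum_n\kappa_t(n)g^n$. For a commuting tuple $x=(x_1,\dots,x_k)$ put $x[t]=\prod_ix_i[t]$, and $x^j=\prod_ix_i^{j_i}$ for $j\in\mathbb Z^k$.

### Two configurations

**Type $H_k$** consists of commuting tuples $x=(x_1,\dots,x_k)$ and $y=(y_1,\dots,y_k)$, and an element $z$ commuting with all $x_i$ and $y_i$. We require
$$x_iy_{i'}x_i^{-1}=y_{i'}z^{c\,\delta_{ii'}}\qquad\text{for a fixed }c\in\{\pm1,\pm2\},$$
and that the products $y^mz^nx^j$ are all distinct.

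**Type $C$** consists of elements $x,w,z,y$ such that $w,z,y$ commute and $x$ commutes with $w$. We require, with fixed signs,
$$x^jyx^{-j}=yz^{\pm j}w^{\pm j^2},\qquad x^jzx^{-j}=zw^{\pm2j}\qquad(j\in\mathbb Z),$$
and that the products $y^mz^nw^lx^j$ are all distinct. In type $C$ we set $k=1$.

From now on, implied constants depend only on $k$, $p$ and $\varphi$.

**Proposition 4.** *Let $2+2/k<p\le\infty$. There is $\eta>0$ such that the following holds for all $T\ge1$ and all integers $a,b,t\ge T$ with $t\le a+b-T$.*

*(i) In type $H_k$,*
$$\big\|x[a]\,(z[t]-z[t+1])\,y[b]\big\|_{(p)}\lesssim2^{-\eta T}.$$

*(ii) In type $C$, for every integer $d\ge\max(t,2t-b)+T$,*
$$\big\|x[a]\,w[d]\,(z[t]-z[t+1])\,y[b]\big\|_{(p)}\lesssim2^{-\eta T}.$$

*The same bounds hold with the factors in the opposite order.*

*Proof.* The last assertion follows from (1), since the kernels are even. We prove (i) and (ii) together. In type $H_k$, omit everything involving $w$, $l$ or $d$. By (1) and (6) we may assume that $T$ is large. Put
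$$b'=\min(b,t)-1,\qquad h=2^{t-b'+4},\qquad M=\lfloor2^{T/(4k)}\rfloor,\qquad N=M^k .$$
The hypotheses give
$$b'\ge T-1,\qquad h\le2^{a-T+5},\qquad M^2h^22^{b'}\le M^22^{d-T+9}\le2^d. \tag{7}$$
Define
$$V=\langle y,z,w\rangle,\qquad S=\{x^{hj}:j\in\{0,\dots,M-1\}^k\},\qquad\nu=w[d]\,(z[t]-z[t+1])\,y[b'].$$

We have $y[b]=y[b']y[b]$. By (6) and (7),
$$|x[a]-x[a]u_S|_1\lesssim Mh2^{-a}\lesssim2^{-3T/4}.$$
By (1), it therefore suffices to bound $\|u_S\nu\|_{(p)}$. We apply Lemma 3. We have $|\hat\nu|\le1$, and every $\psi\in\Omega$ satisfies
$$2^{-t-2}\le|\psi(z)|\le2^{-t},\qquad|\psi(y_i)|\le2^{-b'},\qquad|\psi(w)|\le2^{-d}. \tag{8}$$

*Condition (a).* Suppose it fails. Replacing $\psi$ by $\psi^s$, we find $\psi\in\Omega$ and $j\in\mathbb Z^k\setminus\{0\}$ with all $|j_i|<M$ and $\psi^{x^{hj}}\in\Omega$. Choose $i$ with $j_i\ne0$. Let $\theta,\omega\in[-\frac12,\frac12]$ represent $\psi(z),\psi(w)$. Then $\psi^{x^{hj}}(y_i)-\psi(y_i)$ is represented by the real number
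$$D=c\,hj_i\theta\quad\text{(type }H_k),\qquad D=\pm hj\theta\pm h^2j^2\omega\quad\text{(type }C).$$
By (8), the term containing $\theta$ has modulus between $4\cdot2^{-b'}$ and $32M2^{-b'}$. By (7), the term containing $\omega$ has modulus at most $2^{-b'}$. For large $T$ this gives $3\cdot2^{-b'}\le|D|\le\frac12$. But (8) shows that $D$ is within $2\cdot2^{-b'}$ of an integer. This is a contradiction.

*Condition (b).* For $s=x^{hj}$ and $s'=x^{hj'}$, take $y_i$ with $j_i\neq j'_i$. Its two conjugates are distinct, and $2^{-b'}\le2^{1-T}\le N^{-2}$.

*The cutoff.* Let $R\ge1$ and consider the box
$$B=\{y^mz^nw^l:\ |m_i|\le R2^{b'},\ |n|\le R2^t,\ |l|\le R2^d\}.$$
By the first moment bound in (6), $\sum_{v\notin B}|\nu(v)|\lesssim R^{-1}$. Conjugate an element of $B$ by some $s\in S$. This leaves $m$ unchanged, and changes $n$ by at most
$$2kMhR2^{b'}=32kMR2^t .$$
By (7), it changes $l$ by at most
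$$2MhR2^t+M^2h^2R2^{b'}\le2R2^d .$$
So, for a large constant $K=K(k)$, the function
$$U(y^mz^nw^l)=\prod_i\varphi\Big(\frac{m_i}{KR2^{b'}}\Big)\cdot\varphi\Big(\frac n{KMR2^t}\Big)\,\varphi\Big(\frac l{KR2^d}\Big)$$
equals $1$ on $sBs^{-1}$ for every $s\in S$. Moreover,
$$\|\hat U\|_{L_1}\lesssim1,\qquad|U|_2^2\lesssim MR^{k+2}\,2^{kb'+t+d},\qquad|\nu|_2^2\lesssim2^{-(kb'+t+d)} .$$

Lemma 3 now gives
$$\|u_S\nu\|_{(p)}\lesssim M^{-\frac k2+\frac{k+1}p}R^{\frac{k+2}p}+R^{-1}.$$
The exponent of $M$ is negative because $p>2+2/k$. Take $R=M^\delta$ with $\delta>0$ small enough. ∎

## 5. The zig-zag: proofs of Theorems A and B

**Proposition 5.** *$\mathrm{SL}_{3k}(\mathbb Z)$ has a $p$-obstruction for $2+2/k<p\le\infty$, and $\mathrm{Sp}_4(\mathbb Z)$ has one for $4<p\le\infty$.*

Theorems A and B follow from this and Lemmas 1 and 2. For the conjecture on $C^*_r(\mathrm{SL}_3(\mathbb Z))$, only §5.1 with $k=1$ and $p=\infty$ is needed.

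### 5.1. The group $\mathrm{SL}_{3k}(\mathbb Z)$

Divide the indices into three blocks of size $k$. For distinct blocks $I,J$, let $X_{IJ}\cong\mathbb Z^{k^2}$ be generated by the elementary matrices $e_{rs}$ with $r\in I$ and $s\in J$. Put $X_{IJ}[t]=\prod_{r\in I,s\in J}e_{rs}[t]$. Order these groups cyclically:
$$(X_1,\dots,X_6)=(X_{12},X_{13},X_{23},X_{21},X_{31},X_{32}).$$
Any three cyclically consecutive groups have the form $X_{IJ},X_{IK},X_{JK}$, in this order or the opposite one. The middle group commutes with the other two.

**Changing an exponent.** Let $X,Z,Y$ be three consecutive groups, read in either direction. If $a,b,t\ge T$ and $t\le a+b-T$, then
$$\big\|X[a]\,(Z[t]-Z[t+1])\,Y[b]\big\|_{(p)}\lesssim2^{-\eta T}. \tag{9}$$

To see this, change the $k^2$ factors of $Z[t]$ one at a time. Consider the factor belonging to $z=e_{rs}\in Z=X_{IK}$. The tuples $(e_{rl})_{l\in J}$ and $(e_{ls})_{l\in J}$ lie in the two neighbouring groups. Call $x$ the one in $X$ and $y$ the one in $Y$. With $z$, they form a configuration of type $H_k$. The corresponding term of the telescoping sum is
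$$\alpha\;x[a]\,(z[t]-z[t+1])\,y[b]\;\beta,\qquad |\alpha|_1,|\beta|_1\lesssim1 .$$
So (9) follows from Proposition 4(i) and (1).

**Reversing the order.** For the same $X,Z,Y$,
$$\big|X[a]Z[t]Y[b]-Y[b]Z[t]X[a]\big|_1\lesssim2^{a+b-t}. \tag{10}$$
Indeed, take elements of $X$ and $Y$ with off-diagonal blocks $P$ and $Q$. Their commutator is the element of $Z$ with block $\pm PQ$ or $\pm QP$. By (6), multiplying $Z[t]$ by it changes $Z[t]$ by $O(|P|_1|Q|_12^{-t})$ in $\ell_1$. Sum over $P$ and $Q$ using the first moment bound.

**The sequence.** For a vector $\mathbf t=(t_1,\dots,t_6)$ of positive integers, define
$$W(\mathbf t)=X_1X_2X_3\,X_4X_5X_6,\qquad W'(\mathbf t)=X_3X_2X_1\,X_6X_5X_4,$$
where each $X_i$ stands for $X_i[t_i]$. In both words, any three successive letters are cyclically consecutive. Put
$$\boldsymbol\sigma^0=(1,3,1,1,3,1),\qquad\mu_n=W(n\boldsymbol\sigma^0).$$
Then $\sum_g\mu_n(g)=1$, and $|\mu_n|_\infty\lesssim|X_1[n]|_\infty\to0$.

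Let $\mathbf e_i$ be the $i$-th coordinate vector. We claim that there is $\eta'>0$ such that, for every $i$,
$$\|W(\mathbf t+\mathbf e_i)-W(\mathbf t)\|_{(p)}\lesssim n2^{-\eta'n}\quad\text{whenever }n\sigma^0_j\le t_j\le(n+1)\sigma^0_j\text{ for all }j. \tag{11}$$
A bounded number of such steps leads from $\mu_n$ to $\mu_{n+1}$. So (11) implies $\sum_n\|\mu_{n+1}-\mu_n\|_{(p)}<\infty$, and $(\mu_n)$ is a $p$-obstruction.

**Proof of (11).** We may assume that $n$ is large. Say that $\mathbf t$ has *shape* $\boldsymbol\sigma\in(0,\infty)^6$ if $\mathbf t=n\boldsymbol\sigma+O(1)$. Call an interior letter $i$ of a word *free* at $\boldsymbol\sigma$ if $\sigma_i$ is strictly less than the sum of the entries of its two neighbours. We have two operations.

* Fix a compact set of shapes at which $i$ is free. On it, (9) applies with $T$ equal to a fixed positive multiple of $n$. By (1), changing $t_i$ by $1$ changes the word by $O(2^{-\eta'n})$ in $\|\cdot\|_{(p)}$.
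* At shape $\boldsymbol\sigma^0$, (10) gives $|W(\mathbf t)-W'(\mathbf t)|_1\lesssim2^{-n}$. So at this shape we may switch between the two words.

The table shows how to make each letter free, starting from $\boldsymbol\sigma^0$.

| $i$ | word | preparation | why $i$ is then free |
|---|---|---|---|
| 3 | $W$ | none | $\sigma_3<\sigma_2+\sigma_4=4$ |
| 4 | $W$ | none | $\sigma_4<\sigma_3+\sigma_5=4$ |
| 2 | $W$ | raise $\sigma_3$ from 1 to 3 | $\sigma_2=3<\sigma_1+\sigma_3=4$ |
| 5 | $W$ | raise $\sigma_4$ from 1 to 3 | $\sigma_5=3<\sigma_4+\sigma_6=4$ |
| 1 | $W'$ | none | $\sigma_1=1<\sigma_2+\sigma_6=4$ |
| 6 | $W'$ | none | $\sigma_6=1<\sigma_1+\sigma_5=4$ |

Each preparation consists of $2n$ unit changes of one exponent. By the first two rows, the letter being changed is free throughout.

To prove (11), switch to the indicated word, make the preparation, and increase $t_i$ by $1$. Then undo the preparation and return to $W$. This takes $O(n)$ steps, and all the shapes used lie on finitely many fixed compact segments. Each step costs $O(2^{-\eta'n})$, which proves (11). ∎

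### 5.2. The group $\mathrm{Sp}_4(\mathbb Z)$

List the roots in cyclic order, with indices modulo $8$:
$$\alpha_1=(0,2),\quad\alpha_2=(1,1),\quad\alpha_3=(2,0),\quad\alpha_4=(1,-1),\quad\alpha_{i+4}=-\alpha_i .$$
Odd indices are long roots and even indices are short roots. Let $g_i\in\mathrm{Sp}_4(\mathbb Z)$ be the standard generator of the root subgroup of $\alpha_i$. The Chevalley commutator relations give the following.

* For odd $i$, the triple $(x,z,y)=(g_{i-1},g_i,g_{i+1})$ has type $H_1$, with $c=\pm2$.
* Four consecutive roots, read in either direction starting from a short one, have the form $\alpha,\ \beta+2\alpha,\ \beta+\alpha,\ \beta$. The corresponding generators $(x,w,z,y)$ have type $C$.

**Reversing the order.** In type $C$, if $t\ge a+b+T$ and $d\ge a+t+T$, then
$$\big|x[a]w[d]z[t]y[b]-y[b]z[t]w[d]x[a]\big|_1\lesssim2^{-T}. \tag{12}$$
Indeed, put $\nu=y[b]z[t]w[d]$. Conjugation by $x^j$ sends $y^mz^nw^l$ to $y^mz^{n\pm jm}w^{l\pm2jn\pm j^2m}$. Use (6) to remove first the shift in $l$ and then the shift in $n$. This gives
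$$|x^j\nu x^{-j}-\nu|_1\lesssim(|j|2^t+j^22^b)2^{-d}+|j|2^{b-t}.$$
Summing against $|\kappa_a(j)|$ bounds the left side of (12) by a constant times $2^{a+t-d}+2^{2a+b-d}+2^{a+b-t}$. This proves (12).

**The sequence.** With $g_i$ standing for $g_i[t_i]$, put
$$W(\mathbf t)=g_1g_2g_3g_4\,g_5g_6g_7g_8,\qquad W'(\mathbf t)=g_4g_3g_2g_1\,g_8g_7g_6g_5,$$
$$\boldsymbol\sigma^0=(2,6,10,2,2,6,10,2),\qquad\mu_n=W(n\boldsymbol\sigma^0).$$
Again $\mu_n$ has total mass $1$ and $|\mu_n|_\infty\to0$, so it suffices to prove (11).

Since $6>2+2$ and $10>2+6$, (12) lets us switch between $W$ and $W'$ at shape $\boldsymbol\sigma^0$. Proposition 4 lets us change the exponent of a free letter, where *free* now means the following.

* An interior long letter is free if its entry is less than the sum of the entries of its neighbours.
* A short letter $z$ is free if the word contains a type $C$ block $x,w,z,y$, in this order or the opposite one, with
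$$\sigma_z<\sigma_x+\sigma_y,\qquad\sigma_z<\sigma_w,\qquad2\sigma_z<\sigma_y+\sigma_w .$$

The following table handles four letters in the word $W$.

| $i$ | preparation | why $i$ is then free |
|---|---|---|
| 4 | none | $(x,w,z,y)=(g_2,g_3,g_4,g_5)$: $\ \sigma_4<8$, $\ \sigma_4<10$, $\ 2\sigma_4<12$ |
| 5 | none | $\sigma_5<\sigma_4+\sigma_6=8$ |
| 3 | raise $\sigma_4$ from 2 to 5 | $\sigma_3=10<\sigma_2+\sigma_4=11$ |
| 6 | raise $\sigma_5$ from 2 to 6 | $(x,w,z,y)=(g_8,g_7,g_6,g_5)$: $\ 6<8$, $\ 6<10$, $\ 12<16$ |

The first two rows also show that the letter changed in each preparation stays free throughout.

Read backwards, $W'$ is $W$ with all indices shifted by $4$. The shape $\boldsymbol\sigma^0$ is invariant under this shift. So the shifted table handles the letters $8,1,7,2$ in $W'$. The argument at the end of §5.1 now gives (11). This completes the proof of Proposition 5, and of Theorems A and B. ∎

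## 6. Proof of Theorem C

Haagerup and Kraus [HK] proved that $C_r^*(\Lambda)$ has the OAP (see also [dlS22, §2]). That is, there is a net of finite rank maps $\Phi_\alpha$ such that $\Phi_\alpha\otimes\mathrm{id}\to\mathrm{id}$ pointwise on $C^*_r(\Lambda)\otimes\mathcal K(\ell_2)$. Applied to diagonal matrices, this gives uniform convergence on null sequences. Every compact set lies in the closed convex hull of a null sequence, so $C^*_r(\Lambda)$ has the AP.

We turn to the BAP. Let $y,z$ be a basis of $V=\mathbb Z^2$. Choose $x,x'\in\mathrm{SL}_2(\mathbb Z)$ with
$$xyx^{-1}=yz,\quad xzx^{-1}=z,\qquad x'zx'^{-1}=zy,\quad x'yx'^{-1}=y .$$
Fix $N\ge1$ and an integer $t_0$ with $2^{t_0}\ge32N^2$. Put
$$S=\{x^{16j}:0\le j<N\},\qquad S'=\{x'^{16j}:0\le j<N\},\qquad\mu_t=u_S\,y[t]z[t]\,\check u_{S'} .$$
We claim that, with a constant independent of $N$, $t_0$ and $t_1$,
$$\|\mu_{t_0}-\mu_{t_1}\|_{(\infty)}\lesssim N^{-1/2}\qquad\text{for all }t_1>t_0. \tag{13}$$

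Write $y[t_0]z[t_0]-y[t_1]z[t_1]=\nu+\nu'$, where
$$\nu=\sum_{t_0\le t<t_1}y[t]\,(z[t]-z[t+1]),\qquad\nu'=\sum_{t_0\le t<t_1}(y[t]-y[t+1])\,z[t+1].$$
At any $\psi\in\widehat V$, at most three terms of each sum have nonzero Fourier transform. So $|\hat\nu|,|\hat\nu'|\le3$. If $\hat\nu(\psi)\ne0$, then
$$0<|\psi(z)|\le2^{-t_0},\qquad|\psi(y)|\le\min\big(2^{-t_0},\,4|\psi(z)|\big). \tag{14}$$
The same holds for $\nu'$, with $y$ and $z$ exchanged.

We check the hypotheses of Lemma 3 for $S$ and $\nu/3$. Condition (b) is immediate from (14). For (a), suppose that $\psi$ and $\psi^{x^{16j}}$ both satisfy (14), with $0<|j|<N$. Let $\theta\in[-\frac12,\frac12]$ represent $\psi(z)$. Comparing their values at $y$ shows that $16j\theta$ is within $8|\theta|$ of an integer. This contradicts $0<16|\theta|\le|16j\theta|\le\frac12$.

Apply Lemma 3 with $p=\infty$ and $U(y^mz^n)=\varphi(m/L)\varphi(n/L)$, and let $L\to\infty$. We obtain $\|u_S\nu\|_{(\infty)}\lesssim N^{-1/2}$. In the same way, $\|u_{S'}\nu'\|_{(\infty)}\lesssim N^{-1/2}$. Since $\check\nu'=\nu'$, (1) gives the same bound for $\nu'\check u_{S'}$. Now (13) follows from (1).

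Let $\Phi$ be a finite rank operator on a group C\*-algebra of $\Lambda$, and put $\rho(g)=\langle g^{-1},\Phi g\rangle$. For a finite rank operator on $A(\Lambda)$, put $\rho(g)=\langle\Phi g^{-1},g\rangle$ instead. In both cases, the definition of the projective norm gives
$$\Big|\sum_gm(g)\rho(g)\Big|\le\|\Phi\|\,\|m\|_{(\infty)}\qquad(m\in\ell_1(\Lambda)).$$

The Fourier coefficients of any element of $L_1(\mathcal L\Lambda)$ vanish at infinity. Since $\Phi$ has finite rank, it follows that $\rho\in c_0(\Lambda)$. Also $|\mu_t|_1\lesssim1$ and $|\mu_t|_\infty\to0$, so $\sum_g\mu_t(g)\rho(g)\to0$. Letting $t_1\to\infty$ in (13) gives
$$\Big|\sum_g\mu_{t_0}(g)\rho(g)\Big|\lesssim N^{-1/2}\|\Phi\| .$$

Suppose that finite rank operators of norm at most $K$ converge pointwise to the identity. The associated functions $\rho$ are bounded by $K$ and converge pointwise to $1$. The left side above then tends to $\sum_g\mu_{t_0}(g)=1$. Hence $1\lesssim KN^{-1/2}$ for every $N$, which is impossible. ∎
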